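\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\coker}{\operatorname{coker}}
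\newcommand{\im}{\operatorname{im}}
\newcommand{\el}{\operatorname{el}}
\DeclareMathOperator*{\Rlim}{Rlim}

\begin{document}

\title[Finite determinacy of nearby cycles]
{Finite determinacy of nearby cycles and Krasner's principle in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
How many orders of a degenerating family does one need in order to know its nearby cycles and their monodromy? Two examples suggest the answer, which is made precise in \S\ref{sec-results}. The monodromy of the node
$$xy=t^a$$
is the $a$th power of a Dehn twist. Modulo $t^a$ this family cannot be told from $xy=t^{a+1}$, whereas a perturbation of higher order is removed by rescaling $x$. Along every arc in the family, one of the two partial derivatives has valuation at most $a/2$. So the threshold is twice the valuation of the Jacobian.

The second example is the quadratic extension of $\FF_2[[t]]$ given by
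$$x^2+t^Nx+t=0,$$
with Jacobian $t^N$. Adding $t^{2N}$ changes the extension and adding terms of higher order does not. The same equation makes sense over a totally ramified extension of $\ZZ_2$ with uniformizer $t$, and if $t^{2N+1}$ divides $2$ then the two families coincide modulo $t^{2N+1}$. They have different characteristics, so they are not isomorphic even locally. Krasner and Deligne \cite{Kr57,De84} showed that the Galois actions on the roots agree nevertheless. We prove this in every dimension, with the same threshold.

Let $\cO$ be a complete discrete valuation ring with uniformizer $t$ and fraction field $K$. Let $X$ be a flat $\cO$-scheme of finite type with smooth generic fibre, and write $\cO_k$, $X_k$ for the reductions modulo $t^k$. Some power $t^N$ annihilates the functor $T^1(X/\cO,-)$, and we call such an $N$ an \emph{exponent} of $X$. For a hypersurface $g=0$ this means that $t^N$ lies in the ideal generated by $g$ and its partial derivatives. Let $R\Psi_X$ be the complex of nearby cycles with coefficients $\ZZ/\ell^n$, where $\ell$ is invertible in $\cO$. Let $G_K^u$ be the ramification groups of $K$ in the upper numbering.

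\begin{theorem}\label{thm-intro}
Assume that the residue field is perfect, that $N\ge1$ is an exponent of $X$ and that $k>2N$. Let $X'$ be flat and of finite type over a second complete discrete valuation ring $\cO'$, of any characteristic. Given compatible isomorphisms $\cO_k\cong\cO'_k$ and $X_k\cong X'_k$,
\begin{enumerate}
\item the groups $G_K^{k-1}$ and $G_{K'}^{k-1}$ act trivially on the nearby cycles of $X$ and $X'$,
\item there is an isomorphism $R\Psi_X\cong R\Psi_{X'}$, equivariant for the Krasner--Deligne isomorphism $G_K/G_K^{k-1}\cong G_{K'}/G_{K'}^{k-1}$, and
\item if $X$ and $X'$ are proper then $H^i(X_{\bar K},\ZZ_\ell)\cong H^i(X'_{\bar K'},\ZZ_\ell)$ as Galois representations, for all $i$.
\end{enumerate}
For every $N\ge1$, all three statements can fail for $k=2N$.
\end{theorem}

Nothing is assumed about the singularities of the special fibre, and $X$, $X'$ need not belong to a common family. We also prove versions for motives, for $p$-torsion coefficients in mixed characteristic, and for complex spaces. The last of these has the following consequence.

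\begin{corollary}\label{cor-intro}
Let $X$ be proper and flat over a complex disc, with exponent $N$. Then $X_{2N+1}$ determines the diffeomorphism type of the nearby fibre, the geometric monodromy, and the triangle $\ZZ\to\Psi\ZZ\to\Phi\ZZ$ of nearby and vanishing cycles.
\end{corollary}

Our starting point is the work of Ruddat \cite{Ru18}. He showed that, over a fixed base, a thick enough $X_k$ determines $X$ \'etale locally and determines the log structure on the special fibre. He deduced the finite determinacy of the above triangle for relatively log smooth families, and expressed the hope for general results on nearby cycles and the Lefschetz trace formula. Theorem~\ref{thm-intro} and \S\ref{sec-application} provide them. For $\cO=\cO'$, finite determinacy of nearby cycles is due to Illusie for semistable families \cite[A.4]{Na98} and to Kisin for log smooth ones \cite{Ki03}. See \cite{AO20} for the topology in the log smooth case. For general $X$ there is Berkovich's continuity theorem \cite{Be94,Be96}: morphisms of formal schemes that agree to a high, unspecified order induce the same map on the cohomology sheaves of $R\Psi$. Kisin proved local constancy of Galois representations within a given family \cite{Ki99}.

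For $\cO\ne\cO'$, relative dimension zero is treated in \cite{Kr57,De84,Ha14}, and particular spaces attached to reductive groups are compared in \cite{LH24,BI26}. Hu \cite{Hu21} bounds the ramification of nearby cycles in a different situation, namely for ramified coefficients on semistable families in equal characteristic. We know of no earlier comparison over close fields, and no bound in terms of the Jacobian, for general $X$ of positive dimension.

The log structure cannot be used in this generality. For the cusp $x^2-y^3=t$ it is generated by $t$, so its Kato--Nakayama space has no vanishing cycles. We use instead the space of arcs in $X$ modulo $t^{k/2}$. It depends only on $X_k$, and the rigid generic fibre of $X$ is a bundle of balls over it. A second bundle of balls, made of Witt vectors, joins the two base fields. The ramification bound comes from joining an element of $G_K^{k-1}$ to the identity by a path of untilts that is constant modulo $t^k$.

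Several ideas here have predecessors. The lifting lemma is Newton's method in the form of Elkik \cite{El73}. Fibrations of truncated arcs are basic to motivic integration \cite{DL99}. That close maps are ball-homotopic is used by Ayoub and Vezzani \cite{Ay15,Ve19}. Ramification is measured by tubes in \cite{De84,AS02}, and Hattori \cite{Ha14} compared the components of such tubes by tilting. Our way of tilting cohomology follows \cite[\S2.2]{CS24}.

\section{Finite determinacy results}\label{sec-results}
The results of this section are proved in \S\ref{sec-proofs}. We treat $p$-torsion coefficients in \S\ref{sec-p}, and Galois representations and traces in \S\ref{sec-application}.

If $A=P/I$ with $P$ a polynomial ring over $B$, and $M$ is an $A$-module, then
$$T^1(A/B,M)=\coker\big(\operatorname{Der}_B(P,M)\to\Hom_P(I,M)\big).$$
This is independent of the presentation, and does not change if $A$ is replaced by an \'etale $A$-algebra acting on $M$. If $A$ is flat over $B$ and $t^kM=0$, it can be computed from $A/t^k$ over $B/t^k$. See \cite{LS67}.

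\begin{setup}
Let $\cO$ be a complete discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $\kappa$. Let $X$ be a flat $\cO$-scheme of finite type with special fibre $X_s$. Let $\Lambda$ be a finite commutative ring whose order, except in \S\ref{sec-p}, is invertible in $\cO$. We view $R\Psi_X=R\Psi(\Lambda)$ in the derived category of sheaves on $X_{\bar s}$ with continuous $G_K$-action \cite[XIII]{SGA7}.

A \emph{point ring} is the valuation ring $V$ of a complete, algebraically closed, real valued extension of $K$. We normalize $v(t)=1$. For rational $a\geq 0$ we write $t^a$ for any element of valuation $a$.
\end{setup}

\begin{definition}
Let $k,h$ be rational with $0\le h<k/2$. We call $X$ \emph{$k$-admissible with constant $h$} if
$$t^h\,T^1(X/\cO,M)=0$$
for every point ring $V$, every $y\in X(V/t^k)$ and every $V/t^k$-module $M$. Here $T^1$ is computed on an affine neighbourhood of $y$, whose coordinate ring acts on $M$ through $y$.
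\end{definition}

For an integer $k$ this is a condition on $X_k$ alone. If $N$ is an exponent of $X$, it holds with $h=N$ for all $k>2N$.

\begin{theorem}[\bf \'etale]\label{thm-etale}
Let $k\ge1$ be an integer. To every $\cO_k$-scheme $Z$ of finite type one can attach a complex $\Psi_Z$ on $Z_{\bar s}$ with continuous $G_K$-action, contravariantly in $Z$, together with a natural map
$$\Psi_{X_k}\longrightarrow R\Psi_X$$
that is an isomorphism whenever $X$ is $k$-admissible.
\end{theorem}

Thus for $k$-admissible $X,X'$, each $\cO_k$-morphism $\varphi:X'_k\to X_k$ induces a map $\varphi_s^*R\Psi_X\to R\Psi_{X'}$, compatibly with composition. It is the usual map if $\varphi$ lifts. Note that $\Psi_Z$ is defined even when $Z$ has no flat lifting.

For the next two theorems, assume that $\kappa$ is perfect of characteristic $p>0$.

\begin{theorem}[\bf ramification]\label{thm-ram}
If $X$ is $k$-admissible for a rational $k>1$, then $G_K^{k-1}$ acts trivially on all $R^q\Psi_X$. In particular, if $N\ge1$ is an exponent of $X$ then $G_K^u$ acts trivially for all $u>2N-1$.
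\end{theorem}

\begin{theorem}[\bf close fields]\label{thm-close}
Let $k\ge2$ be an integer. Let $\cO'$ be a second complete discrete valuation ring, and fix an isomorphism $\cO_k\cong\cO'_k$ and uniformizers $t,t'$ that it matches.
\begin{enumerate}
\item Krasner's rule $\cO[x]/(f)\mapsto\cO'[x]/(f')$, for monic $f\equiv f'$ modulo $t^k$, induces an isomorphism $G_K/G_K^{k-1}\cong G_{K'}/G_{K'}^{k-1}$ over $G_\kappa$. Call this group $\Gamma$.
\item Let $X$ be $k$-admissible, let $X'$ be flat of finite type over $\cO'$, and let $\varphi:X'_k\to X_k$ be an isomorphism over $\cO_k$. Then $X'$ is $k$-admissible. Both $R\Psi_X$ and $R\Psi_{X'}$ are inflated from complexes with continuous $\Gamma$-action, and $\varphi$ induces an isomorphism between these. It is natural in $\Lambda$ and with respect to morphisms of the truncations.
\end{enumerate}
\end{theorem}

Part (1) is due to Krasner and Deligne. We reprove it in the form needed for (2). If $\kappa$ has characteristic zero, then $G_K^u$ is trivial for $u>0$, and by Cohen's theorem $\cO_k\cong\cO'_k$ lifts to $\cO\cong\cO'$. So in that case Theorem~\ref{thm-etale} suffices.

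Let $f:\mathfrak X\to\mathcal M(K)$ be the generic fibre of the $t$-adic completion of $X$, viewed as an arc-sheaf on Banach $K$-algebras as in \cite{Sch24}. Its \emph{ball-homotopy type} is its image in the localization of arc-hypersheaves at the projections $\mathbb B_Y\to Y$ from closed unit balls. An effective Berkovich motive is a finitary ball-invariant arc-hypersheaf of complexes \cite[Def.~1.2]{Sch24}.

\begin{theorem}[\bf motivic]\label{thm-motivic}
For $k$-admissible $X$, with $k$ an integer, the ball-homotopy type of $\mathfrak X$ over $K$ is a functor of $X_k$. Hence so is $f_*f^*\mathcal E$ for every effective Berkovich motive $\mathcal E$ over $K$.

In the situation of Theorem~\ref{thm-close}(2), there are complete algebraically closed extensions $C/K$ and $C'/K'$ with the same tilt and the following property. If effective motives $\mathcal E,\mathcal E'$ over $C,C'$ correspond under tilting, then so do $f_{C*}f_C^*\mathcal E$ and $f'_{C'*}f_{C'}^{\prime*}\mathcal E'$.
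\end{theorem}

For a complex space over a disc $\Delta$ with coordinate $t$, exponents are defined in the same way, using presentations by convergent power series at the points of the central fibre.

\begin{theorem}[\bf analytic]\label{thm-analytic}
Let $X,X'$ be complex spaces, proper and flat over $\Delta$, and let $N$ be an exponent of $X$. Let $\varphi:X'_k\to X_k$ be an isomorphism over $\Delta$ with $k>2N$. After shrinking $\Delta$, there is a homeomorphism $X'\to X$ over $\Delta$ that equals $\varphi$ on the central fibre and is a diffeomorphism over $\Delta\setminus\{0\}$.
\end{theorem}

The following standard fact shows that these theorems apply to all generically smooth families.

\begin{lemma}[existence of exponents]\label{lem-exponent}
If $X_K$ is smooth then $X$ has an exponent. The same holds for a proper flat family over $\Delta$ that is smooth away from $0$. For a local complete intersection, any $N$ with $t^N\mathcal T^1_{X/\cO}=0$ is an exponent.
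\end{lemma}

\begin{remark}[sharpness]\label{rem-sharp}
Over $\FF_2[[t]]$, the schemes $x^2+t^Nx+t=0$ and $x^2+t^Nx+t+t^{2N}=0$ have exponent $N$ and agree modulo $t^{2N}$. Setting $x=t^Ny$ turns them into $y^2+y=t^{1-2N}$ and $y^2+y=t^{1-2N}+1$. These are distinct quadratic extensions, both with ramification break $2N-1$. So the bounds $k>2N$ and $u>2N-1$ are optimal.

If $2\in\cO^\times$, the double point $x^2=t^a$ is $k$-admissible exactly for $k>a$. This too is optimal, since $x^2=t^{a+1}$ has different monodromy. The semistable family $z_1\cdots z_r=t$ is $2$-admissible with constant $1-1/r$.
\end{remark}

\section{Proofs of the finite determinacy results}\label{sec-proofs}
We first fix some language and recall the results that we use.

\subsection{Test rings}\label{sub-test}
A \emph{test ring} is a product $S=\prod_{i\in J}V_i$ of point rings, and morphisms of test rings are $\cO$-algebra maps. All rings are taken smaller than a fixed large strong limit cardinal. A \emph{space} is a functor $F$ from test rings to sets. For example, every $\cO$-scheme is a space. We write $\el F$ for the category of pairs $(S,y)$ with $y\in F(S)$.

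To \emph{split} $S$ is to write it as a finite product $\prod S_j$ by partitioning $J$. A point of a scheme with values in $S$ or $S/t^a$ lands in affine opens after splitting. Indeed, the pullback of an affine cover is refined by finitely many principal opens $D(f_j)$, and for each $i$ some $f_j$ has a unit as its $i$th component.

A map of spaces $F\to G$ is a \emph{ball bundle} if for each $(S,y)\in\el G$ there is a splitting with
$$F\times_G\Spec S=\Spec\textstyle\prod_jA_j,$$
where $A_j$ is a filtered colimit of polynomial $S_j$-algebras. Ball bundles are stable under base change.

\subsection{Cohomology}\label{sub-coh}
For an $\cO$-algebra $A$, let $\widehat A$ and $A^h$ be its completion and henselization along $t$, and put $\cH(A)=R\Gamma_{\text{\'et}}(\Spec\widehat A[1/t],\Lambda)$. The theorem of Fujiwara--Gabber \cite[Thm.~6.11]{BM21} and Gabber's affine base change theorem \cite{Ga94} give
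\begin{equation}\label{eq-FG}
\cH(A)=R\Gamma(\Spec A^h[1/t],\Lambda)=R\Gamma(\Spec A/t,\,i^*Rj_*\Lambda),
\end{equation}
where $i,j$ are the inclusions of $t=0$ and its complement. So $\cH$ commutes with filtered colimits. As the order of $\Lambda$ is invertible, smooth base change and homotopy invariance over $A/t$ give $\cH(A)=\cH(A[w])$.

A map $A\to B$ is an \emph{$\mathrm{arc}_t$-cover} if each map from $A$ to a point ring extends to $B$ after enlarging the point ring. By \cite[Cor.~6.17]{BM21}, $\cH$ satisfies descent for such covers. Every $A$ has an $\mathrm{arc}_t$-cover by a test ring: take one point ring for each rank one valuation that is nonnegative on $A$ and has $v(t)=1$.

Let $\Lambda(S)=\Lambda^J$ be the ring of locally constant functions on $\Spec S$. For a space $F$, put
$$R\Gamma(F)=\Rlim_{(S,y)\in\el F}\Lambda(S),$$
and write $H^q(F)$ for its cohomology.

\begin{lemma}\label{lem-coh}
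\begin{enumerate}
\item $R\Gamma(F)$ is the cohomology of the $\mathrm{arc}_t$-sheaf associated with $F$, and $R\Gamma(\Spec A)=\cH(A)$.
\item A ball bundle $F\to G$ induces an isomorphism $R\Gamma(G)\to R\Gamma(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The connected components of $\Spec S$ are the spectra of the ultraproducts of the $V_i$. These are valuation rings with algebraically closed fraction field, so they remain strictly henselian after inverting $t$. Hence $\cH(S)=\Lambda(S)$. Since test rings cover every algebra, they define the same topos as all $\cO$-algebras. As $\cH$ is concentrated in nonnegative degrees and satisfies descent, it is the cohomology of $\Lambda$ in this topos. Writing $F$ as the colimit of the $\Spec S$ mapping to it gives (1). In the same way,
\begin{equation}\label{eq-Leray}
R\Gamma(F)=\Rlim_{(S,y)\in\el G}R\Gamma(F\times_G\Spec S).
\end{equation}
For a ball bundle, the terms on the right are $\prod\cH(A_j)=\prod\cH(S_j)=\Lambda(S)$.
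\end{proof}

\subsection{Nearby cycles}\label{sub-psi}
Let $Y$ be of finite type over $\kappa$. Sheaves on $Y_{\bar s}$ with continuous $G_K$-action are the sheaves on the site of pairs $(L,U)$, where $L/K$ is finite Galois with residue field $\kappa_L$, and $U$ is quasi-compact and \'etale over $Y\otimes_\kappa\kappa_L$.

Put $\bar S=S/\sqrt{tS}$. Let $F$ be a space with natural maps $F(S)\to Y(\bar S)$. We define $F_{L,U}(S)$ as the set of triples consisting of $y\in F(S)$, an $\cO$-algebra map $\cO_L\to S$, and a lift to $U$ of the resulting $\bar S$-point of $Y\otimes\kappa_L$. Let $\Psi(F)$ be the complex of sheaves associated with
$$(L,U)\longmapsto R\Gamma(F_{L,U}).$$
It is contravariant in the pair $(F,Y)$. For $F=X$ and $Y=X_s$ we have
\begin{equation}\label{eq-psi}
\Psi(X)=R\Psi_X.
\end{equation}
Indeed, a small affine $U$ lifts to an affine scheme $\Spec A$ \'etale over $X\otimes\cO_L$, and $A^h$ is functorial in $(L,U)$. Test rings are henselian along $\sqrt{tS}$, so $X_{L,U}=\Spec A^h$ as spaces. By \eqref{eq-FG}, $\cH(A^h)$ is the complex of sections of $R\Psi_X$ over $(L,U)$.

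\subsection{Tilting}\label{sub-tilt}
Let $\kappa$ be perfect of characteristic $p$. A \emph{tilted test ring} is a $\kappa$-algebra $T$ that is a product of complete rank one valuation rings with algebraically closed fraction fields. A \emph{pseudo-uniformizer} of $T$ is an element whose components are nonzero non-units. The tilt $S^\flat=\varprojlim_{x\mapsto x^p}S$ of a test ring is a tilted test ring, and we write $b\mapsto b^\sharp$ for the projection to $S$.

Let $R$ be a complete discrete valuation ring with residue field $\kappa$ and uniformizer $\pi$. Put $W_R(T)=W(T)\widehat\otimes_{W(\kappa)}R$, which is $T[[\pi]]$ if $pR=0$. Call $\xi\in W_R(T)$ \emph{primitive} if it is $\pi$ times a unit modulo $[\varpi]$, for some pseudo-uniformizer $\varpi$. Then $W_R(T)/\xi$ is a product of complete rank one valuation rings with algebraically closed fraction fields. Its tilt is $T$, and $b^\sharp$ is the class of $[b]$. This is checked on each factor, by \cite[Ch.~2]{FF18} in mixed characteristic and by Weierstrass division otherwise.

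Conversely, if $R$ maps to a test ring $S$, compatibly with $W(\kappa)$ and with $\pi$ topologically nilpotent, there is a surjection $\theta:W_R(S^\flat)\to S$ with $\theta([b])=b^\sharp$. Any primitive element of $\ker\theta$ generates it, because a surjection of rank one valuation rings is bijective.

\subsection{The upper numbering}\label{sub-upper}
Let $\kappa$ be perfect and $L/K$ finite Galois. Write $\cO_L=\cO[\alpha]$, and let $f$ be the minimal polynomial of $\alpha$. Put
$$\phi(r)=\sum_{\rho\in\Gal(L/K)}\min\{v(\rho\alpha-\alpha),r\}.$$
If $\phi(r)=k$, then $0<r\le k$, and by \cite[IV, \S3, Lemma~3]{Se79}
\begin{equation}\label{eq-upper}
\Gal(L/K)^{k-1}=\{\sigma\mid v(\sigma\alpha-\alpha)\ge r\}.
\end{equation}
If $\beta$ is a root of $f$ nearest to $x\in V$, then $v(f(x))=\phi(v(x-\beta))$. So $\{x\in V\mid v(f(x))\ge k\}$ is the union of the discs $\beta+t^rV$ around the roots. They are pairwise disjoint exactly when \eqref{eq-upper} is trivial.

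\subsection{Preparations}
For $0<m\le k$ and a scheme $Z$ over $\cO$, define the space of truncated arcs
$$F^m_Z(S)=\im\big(Z(S/t^k)\to Z(S/t^m)\big),\qquad F_Z=F_Z^{k/2}.$$
If $k$ is an integer then $F^m_X=F^m_{X_k}$. In the next two statements, $X$ is $k$-admissible with constant $h$.

\begin{lemma}[Lifting arcs]\label{lem-newton}
Every $y\in X(S/t^k)$ agrees modulo $t^{k-h}$ with a point of $X(S)$.
\end{lemma}
\begin{proof}
After splitting $S$ we may assume that $X=\Spec P/I$ with $P=\cO[z_1,\dots,z_n]$, and then that $S=V$. Suppose that $x:P\to V$ satisfies $x(I)\subset t^aV$ with $a\ge k$. The map
$$I\to V/t^{k-h},\qquad g\mapsto x(g)/t^a$$
is $P$-linear. By admissibility at the point $x$ modulo $t^k$, its product with $t^h$ comes from a derivation. So there are $w_i\in V$ with
$$\sum_i x(\partial_ig)\,w_i\equiv t^hx(g)/t^a \mod t^{k-h}\qquad\text{for all }g\in I.$$
Put $x_1(z_i)=x(z_i)-(t^a/t^h)w_i$. By Taylor's formula, the elements of $x_1(I)$ have valuation at least $\min\{a+k-2h,\,2a-2h\}=a+(k-2h)$. Start with any lift of $y$ and $a=k$, and iterate. Since $k>2h$, the sequence converges to the required point.
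\end{proof}

\begin{proposition}[Arcs form balls]\label{prop-ball}
The generic fibre $X_K$ is smooth at every point that comes from some $X(V)$. For $h<m\le k-h$, the map $X\to F^m_X$ is a ball bundle with finite-dimensional fibres. The coordinates on the fibre through $x\in X(S)$ can be chosen so that, for $b\ge0$, the points congruent to $x$ modulo $t^{m+b}$ are those whose coordinates are divisible by $t^b$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem-newton}, any point of $F_X^m(S)$ lifts to some $x\in X(S)$. Its fibre assigns to a test ring $S_1$ over $S$ the set of $x_1\in X(S_1)$ congruent to $x$ modulo $t^m$. After splitting we may assume that $X=\Spec P/I$, and after a translation over $S$ that $x=0$.

Consider a factor $V$ of $S$, with fraction field $C$, and the differential $d:I\otimes_{P,x}V\to V^n$. Its image is free, so
$$T^1(X/\cO,M)\cong\Hom_V(\ker d,M)\oplus\operatorname{Ext}^1_V(\coker d,M).$$
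Both $\ker d$ and $\coker d$ are finitely presented, hence sums of cyclic modules. Taking $M=V/t^k$ shows that $\ker d$ is torsion and that the nonzero elementary divisors $a_1,\dots,a_c$ of $d$ have valuation at most $h$. In particular $d\otimes C$ is injective, so $X_C$ is smooth of codimension $c$ at $x$.

Split $S$ so that $c$ is the same for all factors. Smith normal form in each factor gives linear coordinates over $S$, and $S$-linear combinations $g_1,\dots,g_c$ of generators of $I$, with
$$g_j=a_jz_j+(\text{terms of degree}\ge2).$$
Substitute $z=t^mw$. Then $\tilde g_j=g_j/(a_jt^m)$ lies in $S[w]$, has no constant term, and is congruent to $w_j$ modulo $t^{m-h}$. So $\tilde g_1,\dots,\tilde g_c,w_{c+1},\dots,w_n$ are coordinates on the $t$-adic completion $S\langle w\rangle$, and
\begin{equation}\label{eq-ball}
S\langle w\rangle/(\tilde g_1,\dots,\tilde g_c)=S\langle w_{c+1},\dots,w_n\rangle.
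\end{equation}

We claim that every $g\in I$ vanishes in this ring. This can be checked on coefficients, hence in each factor $V$. The $g_j$ form a basis of $I\otimes_{P,x}C$, so they generate $I\,C[z]$ near $x$. Thus $ug\in(g_1,\dots,g_c)V[z]$ for some $u\in V[z]$ with $u(0)\ne0$. The image of $u$ in the domain $V\langle w_{c+1},\dots,w_n\rangle$ is nonzero, which proves the claim.

Test rings are $t$-adically complete and $t$-torsion free. So $w_{c+1},\dots,w_n$ identify the fibre with $S_1\mapsto S_1^{n-c}$. The last assertion holds because in \eqref{eq-ball} the elements $w_1,\dots,w_c$ are power series without constant term.
\end{proof}

For the rest of this subsection let $\cO,\cO'$ be as in Theorem~\ref{thm-close}. Write
$$\cO=W(\kappa)[[u]]/(E),\qquad \cO'=W(\kappa)[[u]]/(E'),$$
where $u$ maps to $t$ and $t'$, and each of $E,E'$ is an Eisenstein polynomial or $p$. The isomorphism $\cO_k\cong\cO'_k$ is $W(\kappa)$-linear, so $(E,u^k)=(E',u^k)$.

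Let $\cW$ be the category of pairs $(T,\omega)$, where $T$ is a tilted test ring and $\omega\in W(T)$ is a unit times $[\varpi]$ for some pseudo-uniformizer $\varpi$. Then $E(\omega)$ and $E'(\omega)$ are primitive. So
$$S=W(T)/E(\omega),\qquad S'=W(T)/E'(\omega)$$
are test rings over $\cO$ and $\cO'$ by $u\mapsto\omega$, and
\begin{equation}\label{eq-close}
S/t^k=S'/t'^k,\qquad \Lambda(S)=\Lambda(S').
\end{equation}
For $m\le k$ the ideals generated by $t^m$ and $t'^m$ agree, since both are generated by $[\varpi^m]$. We say that spaces $F$ over $\cO$ and $F'$ over $\cO'$ \emph{correspond} if we are given bijections $F(S)\cong F'(S')$ that are natural on $\cW$.

\begin{proposition}[Changing the base]\label{prop-base}
Every test ring over $\cO$ or $\cO'$ comes from an object of $\cW$. If $F$ and $F'$ correspond, then there is a natural isomorphism $R\Gamma(F)\cong R\Gamma(F')$.
\end{proposition}
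\begin{proof}
Let $\Omega(S)$ be the set of $\omega\in W(S^\flat)$ that are a unit times a Teichm\"uller element and satisfy $\theta(\omega)=t$. By \S\ref{sub-tilt}, the functor $(S,\omega)\mapsto(S^\flat,\omega)$ is an equivalence $\el\Omega\simeq\cW$.

We show that $\Omega\to\Spec\cO$ is a ball bundle. Given $S$, choose $\varpi\in S^\flat$ with $\varpi^\sharp=t$. For every test ring $S_1$ over $S$, the kernel of $\theta$ on $W(S_1^\flat)$ is generated by $\xi=E([\varpi])$, a non-zero-divisor in the Jacobson radical. Comparing valuations shows that each $\omega\in\Omega(S_1)$ is a multiple of $[\varpi]$. Therefore
$$W(S_1^\flat)\to\Omega(S_1),\qquad w\mapsto[\varpi](1+\xi w)$$
is bijective. The functor $S_1\mapsto W(S_1^\flat)=(S_1^\flat)^{\mathbb N}$ is represented by $S[w_0^{1/p^\infty},w_1^{1/p^\infty},\dots]$, which is a filtered colimit of polynomial algebras.

The same applies to the analogous space $\Omega'$ over $\cO'$. The correspondence identifies $\el(F\times\Omega)$ with $\el(F'\times\Omega')$, so Lemma~\ref{lem-coh} gives
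$$R\Gamma(F)\cong R\Gamma(F\times\Omega)\cong R\Gamma(F'\times\Omega')\cong R\Gamma(F').\qedhere$$
\end{proof}

\begin{lemma}[Krasner, Deligne]\label{lem-krasner}
There is an equivalence $L\mapsto L'$ between the finite Galois extensions of $K$ fixed by $G_K^{k-1}$ and those of $K'$ fixed by $G_{K'}^{k-1}$, under which $\Spec\cO_L$ and $\Spec\cO_{L'}$ correspond functorially. Moreover $\kappa_L=\kappa_{L'}$, compatibly with the maps to $\bar S=\bar S'$.
\end{lemma}
\begin{proof}
First, sending a finite separable $L/K$ to the functor $(T,\omega)\mapsto\Hom_\cO(\cO_L,S)$ on $\cW$ is fully faithful. Indeed, the locus where two maps $\cO_L\to S$ agree is given by an idempotent, naturally in $S$. So the graph of a map $\Spec\cO_{L_1}\times\Omega\to\Spec\cO_{L_2}$ has a characteristic function in
$$H^0\big(\Spec(\cO_{L_1}\otimes\cO_{L_2})\times\Omega\big)=H^0(\Spec L_1\otimes_KL_2,\Lambda).$$
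The resulting open and closed subscheme has one geometric point over each geometric point of $\Spec L_1$. It is thus the graph of a unique $K$-morphism.

Now let $L$ be Galois of degree $n$ and fixed by $G_K^{k-1}$. Take $f,r$ as in \S\ref{sub-upper}, and a monic $f'\in\cO'[x]$ congruent to $f$. Let $V,V'$ be point rings that come from one object of $\cW$. By \eqref{eq-close}, the set $D=\{x\in V'\mid v(f'(x))\ge k\}$ is a union of $n$ distinct cosets of $t'^rV'$. If $x\in D$ and $\beta$ is a nearest root of $f'$, then the disc $\beta+(x-\beta)V'$ lies in $D$. A disc is not covered by finitely many smaller discs, so $v(x-\beta)\ge r$. Hence $f'$ has exactly one root in each coset, and is separable.

Since $k\ge2$, the ring $\cO'[x]/(f')$ is local with principal maximal ideal and residue field $\kappa_L$. It is thus the ring of integers of a separable extension $L'$. Matching the roots that are congruent modulo $t^r$ makes $\Spec\cO_L$ and $\Spec\cO_{L'}$ correspond, compatibly with residue fields. By full faithfulness $L'$ has $n$ automorphisms, so it is Galois. By \S\ref{sub-upper} and the shape of $D$, it is fixed by $G_{K'}^{k-1}$. The construction is symmetric in $K$ and $K'$, and the lemma follows.
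\end{proof}

\subsection{Proofs of the statements in \S\ref{sec-results}}

\begin{proof}[Proof of Theorem~\ref{thm-etale}]
Put $\Psi_Z=\Psi(F_Z)$. The map $X\to F_{X_k}$ and \eqref{eq-psi} give $\Psi_{X_k}\to R\Psi_X$. If $X$ is $k$-admissible, then $h<k/2<k-h$. So each $X_{L,U}\to(F_{X_k})_{L,U}$ is a base change of the ball bundle of Proposition~\ref{prop-ball}, and Lemma~\ref{lem-coh} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ram}]
Passing to the completed maximal unramified extension, we may assume that $\kappa$ is algebraically closed. Let $V$ be the ring of integers of the completed algebraic closure of $K$. The sheaf $R^q\Psi_X$ is associated with the groups
$$H^q(\Spec A\otimes V)=\varinjlim_LH^q(\Spec A\otimes\cO_L)$$
for $\Spec A$ \'etale over $X$. These schemes are again $k$-admissible, so we may take $X$ affine.

Fix a finite Galois $L/K$ with uniformizer $\pi$, and $\sigma\in\Gal(L/K)^{k-1}$. As $k>1$, we have $\sigma\pi-\pi\in\pi^2\cO_L$. Consider the spaces
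\begin{align*}
D_0(S)&=\{(\lambda,\varpi)\mid \varpi^\sharp=\lambda(\pi)\},\\
D(S)&=\{(\lambda,\varpi,z)\mid \varpi^\sharp=\lambda(\pi)+z^\sharp\lambda(\sigma\pi-\pi)\},
\end{align*}
where $\lambda\in\Hom_\cO(\cO_L,S)$ and $\varpi,z\in S^\flat$. The map $\Spec V\to\Spec\cO_L$ factors through $D_0$. So it suffices to show that the two maps
\begin{equation}\label{eq-two}
X\times D_0\rightrightarrows X\times\Spec\cO_L
\end{equation}
given by $\lambda$ and $\lambda\sigma^{-1}$ agree on cohomology.

By \S\ref{sub-tilt}, $\el D$ is equivalent to the category of triples $(T,\varpi,z)$, where $\varpi$ is a pseudo-uniformizer of a tilted test ring $T$ and $z\in T$. The test ring of such a triple is
$$S_z=W_{\cO_L}(T)/\xi_z,\qquad \xi_z=\pi+[z](\sigma\pi-\pi)-[\varpi].$$
Likewise $\el D_0$ is the category of pairs $(T,\varpi)$, with test ring $S_0$.

\smallskip
\noindent\underline{Claim:} $S_z/t^k$ and $S_0/t^k$ are the same quotient of $W_\cO(T)$.

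The Galois group acts on $W_{\cO_L}(T)=W_\cO(T)\otimes_\cO\cO_L$ through the second factor. The norm $\eta_z=\prod_\rho\rho(\xi_z)\in W_\cO(T)$ is primitive and vanishes in $S_z$, so $S_z=W_\cO(T)/\eta_z$. The image of $\eta_z$ in $S_0$ is
$$\prod_\rho\big(\rho\pi-\pi+z^\sharp\rho(\sigma\pi-\pi)\big).$$
By \eqref{eq-upper}, its components have valuation at least $\phi(v(\sigma\pi-\pi))\ge k$. In every $S_z$ the element $[\varpi]$ is $\pi$ times a unit. So for each $m$ the ideal $t^mS_z$ is generated by $[\varpi^{m[L:K]}]$. With $b=\varpi^{k[L:K]}$, we get $\eta_z=\alpha\eta_0+\beta[b]$ in $W_\cO(T)$. On replacing a factor of $T$ by its residue field, both $\eta_z$ and $\eta_0$ become $t$ times a unit and $[b]$ becomes zero. Hence $\alpha$ is a unit and $(\eta_z,[b])=(\eta_0,[b])$. This proves the claim.

\smallskip
The ideals generated by $t^{k/2}$ also agree, so $F_X(S_z)=F_X(S_0)$. Let $\mathbb B^\flat$ be the space $S\mapsto S^\flat$. We obtain a functor
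$$q:\el(X\times D)\to\el(F_X\times D)\simeq\el(F_X\times D_0\times\mathbb B^\flat)\to\el(F_X\times D_0).$$
Both arrows come from ball bundles, so $q^*$ is an isomorphism on cohomology.

Since $\sigma(\xi_0)=\xi_1$, the element $\sigma$ induces a $W_\cO(T)$-linear isomorphism $\sigma:S_0\to S_1$. Define $i_0,i_1:\el(X\times D_0)\to\el(X\times D)$ by
$$i_0(T,\varpi,x)=(T,\varpi,0,x),\qquad i_1(T,\varpi,x)=(T,\varpi,1,\sigma x).$$
Modulo $t^k$, the map $\sigma$ is the identification of the claim. So $qi_0=qi_1$, and therefore $i_0^*=i_1^*$. Finally compose $i_0,i_1$ with the projection to $\el(X\times\Spec\cO_L)$. The structure maps $\lambda_j:\cO_L\to S_j$ satisfy $\sigma^{-1}\lambda_1=\lambda_0\sigma^{-1}$. Hence the two composites are naturally isomorphic to the functors given by \eqref{eq-two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-close}]
Part (1) is Lemma~\ref{lem-krasner}. Every point ring over $\cO'$ comes from $\cW$, so \eqref{eq-close} shows that $X'$ is $k$-admissible. Identify $X_k$ and $X'_k$ by $\varphi$. Then $F_X$ and $F_{X'}$ correspond.

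Put $P=G_K^{k-1}$. The pairs $(L,U)$ with $L$ fixed by $P$ form a site for sheaves with continuous $\Gamma$-action. By Lemma~\ref{lem-krasner}, it is equivalent to the analogous site for $K'$, and the spaces $(F_X)_{L,U}$ and $(F_{X'})_{L',U}$ correspond. Propositions~\ref{prop-ball} and~\ref{prop-base} give isomorphisms
$$R\Gamma(X_{L,U})\cong R\Gamma((F_X)_{L,U})\cong R\Gamma((F_{X'})_{L',U})\cong R\Gamma(X'_{L',U}),$$
natural in $(L,U)$, in $\Lambda$ and in the truncation. So the associated complexes of sheaves $\bar\Psi_X$ and $\bar\Psi_{X'}$ on this site are isomorphic.

On the stalk at $\bar x$, the natural map from the inflation of $\bar\Psi_X$ to $R\Psi_X$ is
$$R\Gamma(P,(R\Psi_X)_{\bar x})\to(R\Psi_X)_{\bar x}.$$
It is an isomorphism, because $P$ is a pro-$p$ group that acts trivially on cohomology by Theorem~\ref{thm-ram}. The same holds for $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-motivic}]
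The functor $S\mapsto S[1/t]$, with the supremum norm, identifies test rings with the Banach products of algebraically closed Banach fields over $K$. Every Banach $K$-algebra has an arc-cover by such a product, taken over the points of its Berkovich spectrum. So arc-hypersheaves can be defined on test rings. The space $X$ then sheafifies to $\mathfrak X$, and $\Spec S[w]$ to the unit ball over $S[1/t]$. By Proposition~\ref{prop-ball}, the map $X\to F_{X_k}$ is a colimit of finite disjoint unions of projections from finite-dimensional balls. It is thus a ball-homotopy equivalence, and remains one after any base change. This proves the first part.

For the second part, fix $(T,\omega)\in\cW$ with $T$ a valuation ring. Let $V,V'$ be the associated point rings and $C,C'$ their fraction fields. Tilting identifies test rings over $V$ with test rings over $V'$, and by \eqref{eq-close} it identifies the restrictions of $F_X$ and $F_{X'}$. It also identifies effective motives \cite[Prop.~1.5(iv)]{Sch24}. By the first part, the two direct images can be computed on $F_X$ and $F_{X'}$.
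\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-analytic}]
We construct local isomorphisms, bound the curvature of the fibres, and then average.

The iteration in Lemma~\ref{lem-newton} works with $h=N$ and with $V$ replaced by the local ring of $X'$ at a point of $X'_s$. It gives a formal solution $z=z^0+t^{k-N}w$ of the equations of $X$, where $z^0$ lifts $\varphi$. Artin's theorem \cite[Thm.~1.2]{Ar68} gives a convergent solution of the same form. The resulting map of germs is an isomorphism modulo $t$, hence an isomorphism since $X'$ is flat. So we obtain finitely many isomorphisms $\varphi_\alpha:U'_\alpha\to U_\alpha$ over $\Delta$ that agree with $\varphi$ modulo $t^{N+1}$, where the $U'_\alpha$ cover $X'_s$.

Shrink $\Delta$. Using charts and cut-off functions, embed $X$ in some $\RR^M$ by a map that locally extends to a smooth embedding of an ambient chart in $\CC^n\times\Delta$. All estimates below are uniform for small $t\ne0$, by compactness of the central fibres.

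\smallskip
\noindent\underline{Claim:} The fibre $X_t$ is smooth. For $x\in X_t$ and $\nu\in\RR^M$ normal to $X_t$ at $x$, there is a smooth function $g$ on a ball of fixed radius around $x$ with
\begin{equation}\label{eq-hess}
g|_{X_t}=0,\qquad\nabla g(x)=\nu,\qquad\|\operatorname{Hess}g\|=O(|t|^{-N}|\nu|).
\end{equation}

In a chart, let $X$ have ideal $I=(f_1,\dots,f_r)$, and let $d$ be the differential relative to $\Delta$. Since $t^N$ kills $T^1$ with values in $I/I^2$, there is a map $\rho$ with $\rho\circ d=t^N$ on $I/I^2$. So $d$ is split injective for $t\neq0$, and $X$ is smooth over $\Delta\setminus\{0\}$. Write $\rho(dz_i)=\sum_j\rho_{ij}f_j$. A conormal covector $\sum\nu_idz_i$ at $x$ is then the differential at $x$ of $t^{-N}\sum\nu_i\rho_{ij}(x)f_j$. Take its real part and extend it to $\RR^M$ by a fixed smooth retraction onto the chart. The remaining normal directions come from $t-t(x)$ and from fixed functions that vanish on the chart. This proves the claim.

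\smallskip
By Taylor's formula, $|\langle\nu,y-x\rangle|=O(|t|^{-N}|\nu||y-x|^2)$ for all $x,y\in X_t$. Federer's criterion \cite[Thm.~4.18]{Fe59} gives $\varepsilon>0$ such that each point within $\varepsilon|t|^N$ of $X_t$ has a unique nearest point on $X_t$. In particular, distinct components of $X_t$ are at least $\varepsilon|t|^N$ apart. After decreasing $\varepsilon$, the implicit function theorem shows that the nearest point projection $p_t$ is smooth, also in $t$. The kernel of its differential is the normal space at the image point.

Choose a smooth partition of unity $\chi_\alpha$ subordinate to the $U'_\alpha$, and put $\gamma=\sum\chi_\alpha\varphi_\alpha:X'\to\RR^M$. In a chart, $\varphi_\beta\varphi_\alpha^{-1}$ has the form $z\mapsto z+t^{N+1}(\text{holomorphic})$. So locally on $X_t$,
\begin{equation}\label{eq-small}
\gamma\varphi_\alpha^{-1}-\mathrm{id}\quad\text{has size and Lipschitz constant }O(|t|^{N+1}).
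\end{equation}
We can therefore define $\Theta=p_t\gamma$ on $X'_t$ and $\Theta=\varphi$ on $X'_s$. This map is continuous, and it is smooth for $t\ne0$.

Suppose that $\Theta(x')=\Theta(y')=w\in X_t$. Since $\gamma$ is injective on the compact set $X'_s$, for small $t$ the points $x',y'$ lie in a common neighbourhood where \eqref{eq-small} holds. The points $x=\varphi_\alpha(x')$ and $y=\varphi_\alpha(y')$ are within $O(|t|^{N+1})$ of $w$, and $\nu=\gamma(x')-\gamma(y')$ is normal at $w$. The function $g$ of \eqref{eq-hess} for $(w,\nu)$ vanishes at $x$ and $y$, and has gradient $\nu+O(|t||\nu|)$ between them. So
$$|\langle\nu,x-y\rangle|=O(|t||\nu||x-y|).$$
But \eqref{eq-small} gives $\nu=x-y+O(|t||x-y|)$. For small $t$ this forces $x=y$. The same argument, with a tangent vector at $x$ in place of $x-y$, shows that $\Theta$ is an immersion on $X'_t$.

The points $\Theta(x')$ and $\varphi_\alpha(x')$ are $O(|t|^{N+1})$ apart, so they lie on the same component of $X_t$. Hence $\Theta$ is a local diffeomorphism on $X'_t$ whose image meets every component of $X_t$. The image is open and compact, so it is all of $X_t$. Thus $\Theta$ is a proper continuous bijection, hence a homeomorphism, and it is a diffeomorphism for $t\ne0$.
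\end{proof}

Corollary~\ref{cor-intro} follows, since everything listed there is preserved by such a homeomorphism.

\begin{proof}[Proof of Lemma~\ref{lem-exponent}]
Cover $X$ by finitely many $\Spec A$ with $A=P/I$. After inverting $t$, the map $d:I/I^2\to\Omega_{P/\cO}\otimes A$ is split injective. Clearing denominators gives $\rho$ with $\rho d=t^N$, and then $t^N$ kills every $T^1(A/\cO,M)$. In the analytic case, the coherent sheaf $\mathcal T^1(X/\Delta,I/I^2)$ is supported in $t=0$. So locally a power of $t$ kills the class of the identity, which again gives $\rho$, and the central fibre is compact. If $I/I^2$ is projective, then $T^1(A/\cO,M)=T^1(A/\cO,A)\otimes_AM$.
\end{proof}

\section{Determinacy with \texorpdfstring{$p$}{p}-torsion coefficients}\label{sec-p}
Now let $\cO$ have mixed characteristic $(0,p)$ and let $\Lambda=\ZZ/p^n$. Balls are no longer acyclic, but their cohomology dies on a smaller concentric ball. This still gives finite determinacy over a fixed base, to an order that depends on $n$ and on the degree. Put
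$$c=v(p)\Big(n+\frac1{p-1}\Big).$$

\begin{theorem}[\bf $p$-torsion]\label{thm-p}
Let $i\ge0$ and $k\geq1$ be integers. Consider those $X$ that are $k$-admissible with a constant $h$ such that $k>2h+2ic$. For these, the sheaf $R^i\Psi_X$ with its $G_K$-action is a functor of $X_k$. For proper $X$, so is the $G_K$-module $H^i(X_{\bar K},\ZZ/p^n)$.
\end{theorem}

For smooth, and more generally $F$-smooth, formal schemes, results of this kind are due to Hahn, Levy and Senger \cite{HLS24}, who use syntomic cohomology. Their bounds grow more slowly with the dimension. Theorem~\ref{thm-p} allows arbitrary singularities on the special fibre. We do not claim that its bound is optimal.

\begin{lemma}\label{lem-shrink}
Let $B=\Spec S[w_1,\dots,w_d]$ for a test ring $S$. Then $H^0(B)=\Lambda(S)$, and the map $B\to B$, $w\mapsto t^cw$, is zero on $H^q(B)$ for $q>0$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem-coh}(1) and \eqref{eq-FG}--\eqref{eq-psi} hold for all finite $\Lambda$. First let $d=1$ and $S=V$, with fraction field $C$. The ring $V[w]^h[1/t]$ is a filtered colimit of coordinate rings of affine curves over $C$, so $H^q(B)=0$ for $q\ge2$. As $C\langle w\rangle$ is a principal ideal domain, $H^0(B)=\Lambda$ and $H^1(B)\cong C\langle w\rangle^\times/p^n$. Every unit is a constant times an element of $1+wV\langle w\rangle$ whose higher coefficients have positive valuation. After substituting $t^cw$, it has a $p^n$th root by the binomial series.

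For $d=1$ and general $S$, the same vanishing statements can be checked over each connected component of $\Spec S$, because $\cH$ commutes with filtered colimits. Such a component is the spectrum of a valuation ring $R$ with algebraically closed fraction field. As a space it equals $\Spec V$, where $V$ is the completion of $(R/\bigcap_jt^jR)_{\sqrt{tR}}$. This reduces us to the first case.

So the reduced cohomology of the line over a test ring lies in degree one and is killed by shrinking. By \eqref{eq-Leray}, over any base space, multiplying one coordinate by $t^c$ has the same effect on cohomology as setting it to zero. Apply this to each of the $d$ coordinates in turn. The statement on $H^0$ also follows from \eqref{eq-Leray}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-p}]
Fix $(L,U)$. Write $Y=X_{L,U}$ and $F^m=(F^m_X)_{L,U}$ for $h<m\le k-h$. By \eqref{eq-Leray}, the cone $Q_m$ of $R\Gamma(F^m)\to R\Gamma(Y)$ is the derived limit over $\el F^m$ of the diagram
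$$\cQ_m(S,y)=\operatorname{cone}\big(\Lambda(S)\to R\Gamma(Y\times_{F^m}\Spec S)\big).$$
By Proposition~\ref{prop-ball} and Lemma~\ref{lem-shrink}, this diagram lies in degrees $\ge1$, and the map from its pullback on $\el F^{m+c}$ to $\cQ_{m+c}$ is zero on cohomology. In the derived category of diagrams, a composite of $j$ such maps between complexes in degrees $[1,j]$ vanishes. Applying this to the truncations $\tau_{\le j}$, we find that
$$H^j(Q_m)\to H^j(Q_{m+jc})\quad\text{is zero whenever }m+jc\le k-h.$$

Now take $m=k/2$, so that $h<m-ic$ and $m+ic<k-h$. Consider the exact sequence
$$H^{i-1}(Q_m)\to H^i(F^m)\to H^i(Y)\to H^i(Q_m).$$
The last map factors through $H^i(Q_{m-ic})$, so it is zero. The image of the first map dies in $H^i(F^{m+ic})$, through which the middle map factors. Hence
$$H^i(X_{L,U})\cong\im\big(H^i(F^{k/2})\to H^i(F^{k/2+ic})\big),$$
and the right hand side is a functor of $X_k$ and $(L,U)$. Sheafifying gives $R^i\Psi_X$. For proper $X$, take $U=X_s\otimes\kappa_L$ and pass to the colimit over $L$. By descent along an affine cover and proper base change, the result is $H^i(X_{\bar K},\Lambda)$.
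\end{proof}

\section{Finite determinacy of Galois representations and traces}\label{sec-application}
We return to a prime $\ell$ invertible in $\cO$, and assume that $\kappa$ is perfect. Let $X$ be proper and $k$-admissible for an integer $k\ge2$, and put $H^i(X)=H^i(X_{\bar K},\ZZ_\ell)$.

\begin{theorem}\label{thm-galois}
\begin{enumerate}
\item The group $G_K^{k-1}$ acts trivially on $H^i(X)$. If $N\ge1$ is an exponent of $X$, then the Swan conductor of $H^i(X)\otimes\QQ_\ell$ is at most $2N-1$ times its dimension.
\item The $\cO_k$-endomorphisms of $X_k$ act on $H^i(X)$ and commute with $G_K$. This extends the action of the endomorphisms of $X$.
\item Let $X'$ be proper and flat over $\cO'$, with compatible isomorphisms $\cO'_k\cong\cO_k$ and $X'_k\cong X_k$. Then $X'_{K'}$ is smooth, and $H^i(X)\cong H^i(X')$, equivariantly for $G_K/G_K^{k-1}$ and for the endomorphisms of $X_k$.
\item If in (3) an endomorphism $\varphi$ of $X_k$ lifts to an endomorphism $\varphi'$ of $X'$, then
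$$\sum_i(-1)^i\operatorname{Tr}\big(\varphi^*\mid H^i(X)\otimes\QQ_\ell\big)$$
is the intersection number of the graph of $\varphi'$ with the diagonal of $X'_{K'}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By proper base change, $H^i(X_{\bar K},\ZZ/\ell^n)$ is the hypercohomology of $R\Psi_X$. By Theorem~\ref{thm-ram}, $G_K^{k-1}$ acts trivially on the graded pieces of a finite filtration of this finite $\ell$-group. Being trivial or pro-$p$, it acts trivially on the group itself. The same holds for $G_K^u$ with $u>2N-1$, which gives (1). Parts (2) and (3) follow from Theorems~\ref{thm-etale} and~\ref{thm-close} by taking the limit over $n$. Smoothness follows from Proposition~\ref{prop-ball} and the valuative criterion of properness. Part (4) follows from (3) and the Lefschetz formula on $X'_{\bar K'}$.
\end{proof}

Together with Theorems~\ref{thm-etale}--\ref{thm-close} and Remark~\ref{rem-sharp}, this proves Theorem~\ref{thm-intro}. We end with an example of transferring a theorem from function fields.

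\begin{corollary}
Let $K$ be a finite extension of $\QQ_p$ and assume $k\le v(p)$, so that $\cO_k\cong\kappa[t]/t^k$. If $X_k$ has a proper flat lifting to $\kappa[[t]]$, then $X_K$ satisfies the weight-monodromy conjecture.
\end{corollary}
\begin{proof}
The isomorphism of Galois groups is over $G_\kappa$, so it respects inertia and Frobenius. Hence Theorem~\ref{thm-galois}(3) respects the monodromy and weight filtrations. The conjecture holds for smooth proper varieties in equal characteristic, by Deligne's theorem as completed in \cite{It05}.
\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[AS02]{AS02} A. Abbes, T. Saito: ``Ramification of local fields with imperfect residue fields'', \emph{Amer. J. Math.} \textbf{124}, 2002, 879--920.

\bibitem[AO20]{AO20} P. Achinger, A. Ogus: ``Monodromy and log geometry'', \emph{Tunis. J. Math.} \textbf{2}, 2020, 455--534.

\bibitem[Ar68]{Ar68} M. Artin: ``On the solutions of analytic equations'', \emph{Invent. Math.} \textbf{5}, 1968, 277--291.

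\bibitem[Ay15]{Ay15} J. Ayoub: ``Motifs des vari\'et\'es analytiques rigides'', \emph{M\'em. Soc. Math. Fr.} \textbf{140--141}, 2015.

\bibitem[BI26]{BI26} S. Bartling, K. Ito: ``Close fields, affine Springer fibers and fundamental lemmas'', arXiv:2603.18574.

\bibitem[Be94]{Be94} V. Berkovich: ``Vanishing cycles for formal schemes'', \emph{Invent. Math.} \textbf{115}, 1994, 539--571.

\bibitem[Be96]{Be96} V. Berkovich: ``Vanishing cycles for formal schemes. II'', \emph{Invent. Math.} \textbf{125}, 1996, 367--390.

\bibitem[BM21]{BM21} B. Bhatt, A. Mathew: ``The arc-topology'', \emph{Duke Math. J.} \textbf{170}, 2021, 1899--1988.

\bibitem[CS24]{CS24} K. \v{C}esnavi\v{c}ius, P. Scholze: ``Purity for flat cohomology'', \emph{Ann. of Math.} \textbf{199}, 2024, 51--180.

\bibitem[De84]{De84} P. Deligne: ``Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$'', in \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984, 119--157.

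\bibitem[DL99]{DL99} J. Denef, F. Loeser: ``Germs of arcs on singular algebraic varieties and motivic integration'', \emph{Invent. Math.} \textbf{135}, 1999, 201--232.

\bibitem[El73]{El73} R. Elkik: ``Solutions d'\'equations \`a coefficients dans un anneau hens\'elien'', \emph{Ann. Sci. \'Ec. Norm. Sup.} \textbf{6}, 1973, 553--603.

\bibitem[FF18]{FF18} L. Fargues, J.-M. Fontaine: ``Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique'', \emph{Ast\'erisque} \textbf{406}, 2018.

\bibitem[Fe59]{Fe59} H. Federer: ``Curvature measures'', \emph{Trans. Amer. Math. Soc.} \textbf{93}, 1959, 418--491.

\bibitem[Ga94]{Ga94} O. Gabber: ``Affine analog of the proper base change theorem'', \emph{Israel J. Math.} \textbf{87}, 1994, 325--335.

\bibitem[HLS24]{HLS24} J. Hahn, I. Levy, A. Senger: ``Crystallinity for syntomic cohomology, \'etale cohomology, and algebraic $K$-theory'', arXiv:2409.20543.

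\bibitem[Ha14]{Ha14} S. Hattori: ``Ramification theory and perfectoid spaces'', \emph{Compos. Math.} \textbf{150}, 2014, 798--834.

\bibitem[Hu21]{Hu21} H. Hu: ``Semi-continuity of conductors, and ramification bound of nearby cycles'', arXiv:2102.06105.

\bibitem[It05]{It05} T. Ito: ``Weight-monodromy conjecture over equal characteristic local fields'', \emph{Amer. J. Math.} \textbf{127}, 2005, 647--658.

\bibitem[Ki99]{Ki99} M. Kisin: ``Local constancy in $p$-adic families of Galois representations'', \emph{Math. Z.} \textbf{230}, 1999, 569--593.

\bibitem[Ki03]{Ki03} M. Kisin: ``Endomorphisms of logarithmic schemes'', \emph{Rend. Sem. Mat. Univ. Padova} \textbf{109}, 2003, 247--281.

\bibitem[Kr57]{Kr57} M. Krasner: ``Approximation des corps valu\'es complets de caract\'eristique $p\ne0$ par ceux de caract\'eristique $0$'', in \emph{Colloque d'alg\`ebre sup\'erieure (Bruxelles, 1956)}, 1957, 129--206.

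\bibitem[LH24]{LH24} S.D. Li-Huerta: ``Close fields and the local Langlands correspondence'', preprint, 2024.

\bibitem[LS67]{LS67} S. Lichtenbaum, M. Schlessinger: ``The cotangent complex of a morphism'', \emph{Trans. Amer. Math. Soc.} \textbf{128}, 1967, 41--70.

\bibitem[Na98]{Na98} C. Nakayama: ``Nearby cycles for log smooth families'', \emph{Compositio Math.} \textbf{112}, 1998, 45--75.

\bibitem[Ru18]{Ru18} H. Ruddat: ``Local uniqueness of approximations and finite determinacy of log morphisms'', arXiv preprint, December 2018.

\bibitem[Sch24]{Sch24} P. Scholze: ``Berkovich motives'', arXiv:2412.03382.

\bibitem[Se79]{Se79} J.-P. Serre: ``Local fields'', Graduate Texts in Mathematics \textbf{67}, Springer, 1979.

\bibitem[SGA7]{SGA7} P. Deligne, N. Katz: ``Groupes de monodromie en g\'eom\'etrie alg\'ebrique II'', Lecture Notes in Mathematics \textbf{340}, Springer, 1973.

\bibitem[Ve19]{Ve19} A. Vezzani: ``A motivic version of the theorem of Fontaine and Wintenberger'', \emph{Compos. Math.} \textbf{155}, 2019, 38--88.

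\end{thebibliography}
\end{document}
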